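# Generic Zariski equisingularity implies bi-Lipschitz triviality in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Zariski's canonical stratification of a complex analytic hypersurface is locally bi-Lipschitz trivial along every stratum. This was known for strata of codimension one and two. We also prove that generically linearly Zariski equisingular families of hypersurfaces of any dimension are bi-Lipschitz trivial. Both results follow from a criterion that lifts Lipschitz vector fields from discriminants and averages the lifts over the direction of projection.

## 1. Introduction

Let $X$ be a reduced complex analytic hypersurface. Zariski [Za] attached to each $q\in X$ its *dimensionality type* $\operatorname{dt}(X,q)$. It is $0$ at regular points. At a singular point it is one more than the dimensionality type of the discriminant locus of a generic projection. The sets $X_\sigma=\{\operatorname{dt}=\sigma\}$ are manifolds of codimension $\sigma$ in $X$, and they form the *canonical stratification* of $X$.

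Parusiński's survey [Pa] lists the following open problem:

> Is the canonical Zariski's stratification of a complex analytic hypersurface Lipschitz equisingular?

### Previous results

In every codimension, generic Zariski equisingularity implies topological triviality (Varchenko [Va]), Whitney's conditions (Speder [Sp]) and arc-wise analytic triviality (Parusiński–Păunescu [PP1]). Mostowski [Mo] proved that some stratification, in general not canonical, is locally bi-Lipschitz trivial.

For Zariski's stratification, bi-Lipschitz triviality was known in two cases.

* **Codimension one**, that is, families of plane curves: Pham and Teissier [PT].
* **Codimension two**, that is, families of surfaces in $\mathbb C^3$: Parusiński and Păunescu [PP2], who proved a conjecture of Henry and Mostowski. The case of normal surfaces was announced by Neumann and Pichon [NP]. The surface case is developed further in [PP3, PP4].

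### New results

All Lipschitz conditions refer to the ambient Euclidean metric. Let $X=\{F=0\}$ be a reduced hypersurface germ containing $S=\{y=0\}$, in coordinates $(y,t)\in\mathbb C^m\times\mathbb C^e$. A *bi-Lipschitz trivialization of $X$ along $S$* is a germ of bi-Lipschitz homeomorphism $\Phi(y,t)=(\Psi(y,t),t)$ such that

$$\Phi(y,0)=(y,0),\qquad \Phi(0,t)=(0,t),\qquad C^{-1}|F(y,0)|\le |F(\Phi(y,t))|\le C|F(y,0)|.$$

In particular, $\Phi$ maps $(X\cap\{t=0\})\times\mathbb C^e$ onto $X$.

**Theorem A.** *Let $X\subset(\mathbb C^n,0)$ be a reduced hypersurface germ, and let $S$ be the stratum through $0$ of its canonical stratification. In any coordinates $(y,t)$ with $S=\{y=0\}$, there is a bi-Lipschitz trivialization of $X$ along $S$. It is obtained by integrating Lipschitz vector fields tangent to all strata. Thus $\Phi(y,t)$ lies in the stratum of $(y,0)$ whenever $(y,0)\in X$.*

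A hypersurface germ $X\subset(\mathbb C^m\times\mathbb C^e,0)$ is a *Zariski equisingular family in the coordinates $y_1,\dots,y_m$* if it is empty, or if all of the following hold:

* $m\geq1$ and $X\supset\{y=0\}$;
* the projection forgetting $y_m$ is finite on $X$;
* its discriminant locus is a Zariski equisingular family in the coordinates $y_1,\dots,y_{m-1}$.

For $m\ge4$ it is not known whether generic linear coordinates are generic in Zariski's sense [PP4]. We therefore treat them separately.

**Theorem B.** *Suppose that a nonempty $X$ is a Zariski equisingular family in every linear coordinate system on $\mathbb C^m$ from a nonempty open subset of $GL_m(\mathbb C)$. Then $X$ has a bi-Lipschitz trivialization along $\{y=0\}$, obtained by integrating Lipschitz vector fields.*

Theorem A is new for strata of codimension at least $3$, and Theorem B is new for $m\ge4$. The singularities need not be isolated.

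We understand Lipschitz equisingularity as local bi-Lipschitz triviality along strata, and we do not claim Mostowski's conditions on tangent spaces. For surfaces, [PP2] obtains those conditions after adding polar curves to the stratification.

Both theorems come from a criterion that does not mention Zariski equisingularity. A *vector field* on a subset of $\mathbb C^n$ is a map $v$ from that subset to $\mathbb C^n$. For holomorphic $f$ we write $vf=df(v)$. The field is *tangent* to an analytic set $Y$ if $v(q)\in T_qY$ at each regular point $q$ of $Y$.

Call a hypersurface germ $X$, possibly empty, **L-trivial** along a submanifold germ $S$ if every holomorphic tangent vector field on $S$ extends to a germ of Lipschitz vector field on $(\mathbb C^n,0)$ tangent to $X$. This notion is invariant under holomorphic changes of coordinates.

For a line $\ell\not\subset X$ through $0$, let $\pi_\ell:\mathbb C^n\to\mathbb C^n/\ell$ be the projection. Let $\Delta_\ell$ be its discriminant locus, that is, the zero set of the discriminant of the reduced Weierstrass polynomial of $X$.

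**Theorem C.** *Let $S\subset X$ be a submanifold germ. Let $V\subset\mathbb C^n$ be a linear subspace with $\dim V\ge2$ and $V+T_0S=\mathbb C^n$. Let $E\subset\mathbb P(V)$ be a set, not of Lebesgue measure zero, of lines contained neither in $X$ nor in $T_0S$. If $\Delta_\ell$ is L-trivial along $\pi_\ell(S)$ for every $\ell\in E$, then $X$ is L-trivial along $S$.*

*Moreover, let $Y_1,\dots,Y_b\subset X$ be pure-dimensional analytic germs. If the extensions in the hypothesis can be chosen tangent to all $\pi_\ell(Y_i)$, then those in the conclusion can be chosen tangent to all $Y_i$.*

No uniformity or measurability in $\ell$ is assumed.

### The method

Our averaging resembles a device in the work of Duarte and Giles Flores on the Lipschitz saturation of toric singularities [DG, Lemma 3.3]. They move a Lipschitz function by generic elements of a torus. Since the Lipschitz condition is linear and the translates are in general position, linear combinations of the translates isolate the monomials of the function.

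We work with the shears $(x,z)\mapsto(x-zu,z)$, which move the projection. Each $u$ gives a vector field $v_u$ on $X$, lifted from the discriminant. Tangency is a linear condition, so we may combine these fields. Here the combination serves to produce the Lipschitz property, which we do not prove for any single $v_u$. We prove instead that

$$|v_u(q)-v_u(p)|\le C\,\frac{|q-p|}{\rho_p(u)},$$

where $\rho_p(u)$ is essentially the distance from $u$ to a complex hypersurface depending on $p$. That hypersurface has real codimension two, so $1/\rho_p$ is integrable, and the bound is uniform in $p$. Hence an average of the $v_u$ is Lipschitz.

We use three known ideas. Lemma 2 is a quantitative form of Mostowski's regular projection theorem [Mo]. The interpolation in Lemma 3 is a version of Whitney's [Wh], which is also used in [PP1]. Lemma 5 passes from a Lipschitz bound along fibres to a Lipschitz bound on $X$, in the spirit of the comparison of Zariski saturation and Lipschitz saturation in [PT].

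Throughout, $C$ denotes a positive constant that may change from line to line.

## 2. Two uniform estimates

**Lemma 1.** *Let $A$ be a compact polydisc and $B\subset\mathbb C^k$ an open ball.*

*(a) Let $H(a,x,\lambda)$ be a monic polynomial in $\lambda$ with coefficients holomorphic near $A\times\overline B$. There is $C$ with the following property. If $h$ is holomorphic and nowhere zero on a ball $B(x,r)\subset B$, and $H(a,\cdot,h)\equiv0$ for some $a\in A$, then*
$$|dh(x)|\le C|h(x)|/r.$$

*(b) Let $G$ be holomorphic near $A\times\overline B$, put $Z_a=\{x\in B:G(a,x)=0\}$, and let $B'\Subset B$. There is $C$ such that, whenever $G(a,\cdot)\not\equiv0$,*
$$\int_{B'}\frac{dx}{\operatorname{dist}(x,Z_a)}\le C.$$

*Proof.* By Gabrielov's theorem [BM, Theorem 3.14], the fibres of a relatively compact subanalytic set under a projection have a bounded number of connected components. So for $G$ as in (b) there is $N$ such that:

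(G) For every $a\in A$ and every affine complex line $\ell$, the restriction of $G(a,\cdot)$ to $\ell\cap B$ vanishes identically or has at most $N$ distinct zeros.

(a) The roots of $H$ are bounded, say by $R$. Apply (G) to $H(a,x,c)$, with parameters $a\in A$ and $|c|\le R$. Restrict $h$ to a linear disc of radius $r$ centred at $x$. Only finitely many $c$ satisfy $H(a,x,c)=0$, and $h$ takes any other value at no more than $N$ points of the disc.

It follows that the image of $\log h$ on this disc contains no disc of radius greater than $\pi N$. Otherwise it would contain $\zeta,\zeta+2\pi i,\dots,\zeta+2\pi iN$ for an open set of $\zeta$. By Bloch's theorem, the derivative of $\log h$ at the centre is at most $CN/r$ in modulus.

(b) We use two standard facts about a complex hypersurface $Z\subset B$; see [Ch]. By Wirtinger's formula, its $(2k-2)$-volume is the sum of the volumes of its projections to the coordinate hyperplanes, counted with multiplicity. By Lelong's inequality, its volume in a ball $B(x,s)\subset B$ centred on $Z$ is at least $c_ks^{2k-2}$.

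The first fact and (G) bound the volume of $Z_a$ uniformly in $a$. By the second, for small $s$ a $2s$-separated set of points of $Z_a$ within distance $s$ of $B'$ has at most $Cs^{2-2k}$ elements. Taking a maximal such set gives
$$\operatorname{vol}\{x\in B':\operatorname{dist}(x,Z_a)<s\}\le Cs^2 .$$
Summation over dyadic $s$ proves (b). ∎

## 3. Most directions are regular

Use coordinates $(x,z)\in\mathbb C^{n-1}\times\mathbb C$, where $x=(x',t)\in\mathbb C^k\times\mathbb C^e$, $k\ge1$ and $e\ge0$. Let $V=\{t=0\}$. Identify $u\in\mathbb C^k$ with $(u,0)\in\mathbb C^{n-1}$, and put
$$\pi_u(x,z)=x-zu .$$
The kernel of $\pi_u$ is the line in $V$ spanned by $(u,1)$.

Let $X=\{F=0\}$ be a reduced hypersurface germ through $0$. Assume that $F|_V\not\equiv0$ and that its initial form, of degree $d$, does not vanish identically on the $z$-axis. Weierstrass preparation gives
$$F(x+zu,z)=\text{unit}\cdot P_u(x,z),$$
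where $P_u$ is monic of degree $d$ in $z$, with coefficients holomorphic in $(u,x)$. Fix $\varepsilon\in(0,1]$ so that this holds for $u$ near the closed ball $|u|\le2\varepsilon$ and $(x,z)$ in a fixed neighbourhood of $0$.

Since $F(zu,z)$ has order at least $d$ in $z$, we have $P_u(0,z)=z^d$. Thus $P_u$ is the reduced Weierstrass polynomial of $X$ in the coordinates $(\pi_u,z)$. Its roots tend to $0$ with $x$, uniformly in $u$. Let $D_u(x)$ be its discriminant and $\Delta_u=\{D_u=0\}$.

The set $\Omega=\{p:D_0(\pi_0(p))\ne0\}$ is dense near $0$, and $\Omega\cap X$ is dense in $X$. For $p\in\Omega$ and $|u|\le\varepsilon$ define
$$Z_p=\{u':|u'|<2\varepsilon,\ D_{u'}(\pi_{u'}(p))=0\},\qquad \rho_p(u)=\min\{\varepsilon,\operatorname{dist}(u,Z_p)\}.$$

**Lemma 2.** *There are a neighbourhood $U$ of $0$ and a constant $C$ such that the following hold for all $p\in\Omega\cap U$.*

*(a) $\displaystyle\int_{|u|\le\varepsilon}\frac{du}{\rho_p(u)}\le C$.*

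*(b) Suppose $\rho_p(u)>0$. Let $c_1,\dots,c_d$ be the roots of $P_u(\pi_u(p),\cdot)$, which are distinct, and let $c_0=z(p)$. Then every $q\in X\cap U\cap(p+V)$ satisfies*
$$\min_{0\le j\le d}|z(q)-c_j|\le \frac{C}{\rho_p(u)}\,|\pi_u(q)-\pi_u(p)|. \tag{1}$$

*Proof.* Part (a) follows from Lemma 1(b).

For (b), write $\rho=\rho_p(u)$ and $q=p+(\eta,\lambda)$ with $\eta\in\mathbb C^k$. Then $\pi_u(q)-\pi_u(p)=\eta-\lambda u$. If $|\eta-\lambda u|\ge\rho|\lambda|/2$, then (1) holds with $j=0$.

Otherwise $\lambda\neq0$, and $u'=\eta/\lambda$ lies in $B(u,\rho/2)$. Consider the monic polynomial
$$H(p,u'',\mu)=P_{u''}\big(\pi_{u''}(p),\,z(p)+\mu\big)$$
in $\mu$. On the ball $u''\in B(u,\rho)$ its roots are distinct holomorphic functions $\lambda_j(u'')$, which we number so that $\lambda_j(u)=c_j-c_0$. Since $q=p+\lambda(u',1)\in X$, we have $\lambda=\lambda_j(u')$ for some $j$.

This $\lambda_j$ has no zero. Indeed, a zero would imply $p\in X$. Then $0$ would be a root for every $u''$, and distinctness of the roots would force $\lambda_j\equiv0$.

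Lemma 1(a) now gives $|d\log\lambda_j|\le C/\rho$ on $B(u,\rho/2)$. Hence
$$|z(q)-c_j|=|\lambda_j(u')-\lambda_j(u)|\le \frac{C|\lambda|\,|u'-u|}{\rho}=\frac{C|\eta-\lambda u|}{\rho}.\qquad∎$$

## 4. Lipschitz tangent fields are logarithmic

**Lemma 3.** *Let $w$ be a germ of Lipschitz vector field on $(\mathbb C^m,0)$ tangent to a hypersurface germ $\Delta$. Let $H(x,\lambda)$ be a monic polynomial in $\lambda$ with coefficients holomorphic near $0$. Suppose that, locally outside $\Delta$,*
$$H=\prod_{\nu=1}^N(\lambda-h_\nu)$$
*with the $h_\nu$ holomorphic and nowhere zero. Then $|wh_\nu|\le C|h_\nu|$ outside $\Delta$, in a neighbourhood of $0$.*

*Proof.* We may assume $0\in\Delta$. Put $\omega_\nu=dh_\nu/h_\nu$. On a ball disjoint from $\Delta$ the $h_\nu$ are single-valued, so Lemma 1(a) gives, near $0$,
$$|\omega_\nu|\le C/\operatorname{dist}(\cdot,\Delta). \tag{2}$$
If $m=1$, then $w(0)=0$ and (2) finishes the proof. Assume $m\ge2$.

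*Step 1: a good line.* After a linear change of coordinates, apply Section 3 to the hypersurface $\Delta$, with $V=\mathbb C^m$. By continuity it suffices to bound $\omega_\nu(w)$ at points $p\in\Omega\setminus\Delta$ near $0$. The constants below do not depend on $p$.

By Lemma 2(a) we can choose $u$ with $\rho_p(u)\ge1/C$. Let $c_0,\dots,c_d$ be as in Lemma 2(b). They are distinct, since $p\notin\Delta$. Fix a small $r>0$, and take $p$ so close to $0$ that $|p|<r$ and all $|c_j|<r/2$. For $|\zeta|\le r$ put
$$\gamma(\zeta)=p+(\zeta-c_0)(u,1),\qquad r_j=|\zeta-c_j|,\qquad \delta=\min_{0\le j\le d}r_j .$$
The disc $\gamma$ meets $\Delta$ exactly at $\zeta=c_1,\dots,c_d$. These are simple roots, so the intersections are transverse and occur at regular points of $\Delta$.

Let $q$ be a point of $\Delta$ nearest to $\gamma(\zeta)$. It lies in $U$ if $r$ is small. Since $\pi_u(\gamma(\zeta))=\pi_u(p)$, inequality (1) gives $\delta\le C|q-\gamma(\zeta)|$. By (2),
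$$|\omega_\nu(\gamma(\zeta))|\le C/\delta. \tag{3}$$

*Step 2: interpolation.* Put
$$w_j=w(\gamma(c_j)),\qquad \mu_j=\frac{r_j^{-2}}{\sum_i r_i^{-2}},\qquad W(\zeta)=\sum_{j=0}^d\mu_jw_j .$$
Then $W$ extends smoothly across the $c_j$, with $W(c_j)=w_j$ and $|W|\le C$. With $\bar\partial=\partial/\partial\bar\zeta$ and $b_j=-1/\overline{(\zeta-c_j)}$, differentiation gives
$$\bar\partial W=\sum_{i<j}\mu_i\mu_j(b_j-b_i)(w_j-w_i).$$
Write $a_{ij}=|c_i-c_j|$. We have
$$\mu_j\le\delta^2/r_j^2,\qquad |b_j-b_i|=a_{ij}/(r_ir_j),\qquad |w_j-w_i|\le Ca_{ij}.$$
Also $\delta\le\min(r_i,r_j)$ and $a_{ij}+r_i\le3\max(r_i,r_j)$. Therefore
$$\frac{|\bar\partial W|}{\delta}\le C\sum_{i<j}\frac{\delta^3a_{ij}^2}{(r_ir_j)^3}\le C\kappa,\qquad\text{where }\ \kappa(\zeta)=\sum_{i<j}\frac{a_{ij}^2}{(a_{ij}+r_i)^3}. \tag{4}$$
The function $(1+|\zeta|)^{-3}$ is bounded and integrable on $\mathbb C$. Translating each term of $\kappa$ and rescaling it by $a_{ij}$ thus gives
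$$\sup_{\zeta_0}\int_{\mathbb C}\frac{\kappa(\zeta)}{|\zeta-\zeta_0|}\,dA(\zeta)\le C, \tag{5}$$
with $C$ depending only on $d$.

Let $f_\nu(\zeta)$ be the value of the form $\omega_\nu$ at $\gamma(\zeta)$ on the vector $W(\zeta)$. These functions are defined locally, up to permutation, away from $c_1,\dots,c_d$. The coefficients of $\omega_\nu$ are holomorphic, so (3) and (4) give
$$|\bar\partial f_\nu|\le C\kappa,\qquad\text{and}\qquad |f_\nu|\le C\ \text{ on }|\zeta|=r. \tag{6}$$

*Step 3: the number $M=\sup_{\nu,\zeta}|f_\nu(\zeta)|$ is finite.* Near $\gamma(c_j)$, for $j\ge1$, choose coordinates $(g,x_2,\dots,x_m)$ with $\Delta=\{g=0\}$. After a substitution $g=s^L$, each $h_\nu$ is single-valued and bounded, hence holomorphic. It vanishes at most on $\{s=0\}$, so it is a power of $s$ times a unit. Consequently $\omega_\nu$ is a combination of $dg/g,dx_2,\dots,dx_m$ with bounded coefficients.

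By tangency, the smooth function $dg_{\gamma(\zeta)}(W(\zeta))$ vanishes at $c_j$. By transversality, $g\circ\gamma$ has a simple zero there. So $f_\nu$ is bounded near $c_j$.

*Step 4: the bound on $M$ is uniform.* For $1\le s\le N$, the power sum $\psi_s=\sum_\nu f_\nu^s$ is single-valued and bounded. By (6), $|\bar\partial\psi_s|\le C(1+M)^{s-1}\kappa$.

Subtract from $\psi_s$ the Cauchy transform of $\bar\partial\psi_s$ over the disc. By (5), this transform is bounded by $C(1+M)^{s-1}$. The difference is holomorphic, its singularities at the $c_j$ being removable. The maximum principle and (6) yield
$$|\psi_s|\le C(1+M)^{s-1}.$$
Newton's identities and the usual bound for the roots of a polynomial give $\max_\nu|f_\nu|\le C\max_{s}|\psi_s|^{1/s}$. Hence $M\le C(1+M)^{1-1/N}$, and so $M\le C$.

Finally, $f_\nu(c_0)=(wh_\nu/h_\nu)(p)$. ∎

Taking $H=\lambda-h$, where $h$ is an equation of $\Delta$, we obtain
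$$|wh|\le C|h|. \tag{7}$$
By Gronwall's inequality, the flow of $w$ preserves $\Delta$ and its complement.

## 5. Lifting a vector field

Let $X=\{P(x,z)=0\}$, where $P$ is a reduced Weierstrass polynomial with roots $\xi_1,\dots,\xi_d$ and discriminant locus $\Delta$. Put $\pi(x,z)=x$. Let $w$ be a germ of Lipschitz vector field on the $x$-space, tangent to $\Delta$.

Apply Lemma 3 to $\prod_{i\ne j}(\lambda-\xi_i+\xi_j)$. It gives a constant $M$ such that, near $0$ and outside $\Delta$,
$$|w\xi_i-w\xi_j|\le M|\xi_i-\xi_j|. \tag{8}$$
On $X\setminus\pi^{-1}(\Delta)$ define the *lift* of $w$ by
$$v=(w\circ\pi,\phi),\qquad \phi(x,\xi_j(x))=(w\xi_j)(x).$$

**Lemma 4.** *The lift extends continuously to $X$ near $0$, and it is tangent to $X$. If $Y\subset X$ is a pure-dimensional analytic germ and $w$ is tangent to $\pi(Y)$, then $v$ is tangent to $Y$.*

*Proof.* Let $q=(x_0,z_0)\in X$. Let $m_q(x)$ be the mean of the roots that tend to $z_0$ as $x\to x_0$. It is holomorphic near $x_0$. By (8), $w\xi_j-wm_q\to0$ as $x\to x_0$, for each of these roots. So $\phi$ extends continuously, with
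$$\phi(q)=(wm_q)(x_0).$$
Tangency to $X$ holds outside $\pi^{-1}(\Delta)$, and hence at all regular points.

For $q\in Y$, consider the multiplicity of $z(q)$ as a root of $P(\pi(q),\cdot)$. It is upper semicontinuous with finitely many values, hence locally constant on a dense open subset of $Y$. Since $\pi|_Y$ is finite, on a smaller dense open subset both $Y$ and $\pi(Y)$ are smooth and $\pi:Y\to\pi(Y)$ is a local isomorphism.

Let $q$ lie in this subset. For $q'\in Y$ near $q$, all roots over $\pi(q')$ that are close to $z(q)$ equal $z(q')$. Thus $Y$ is locally the graph of $m_q$ over $\pi(Y)$, and the formula for $\phi(q)$ shows that $v(q)\in T_qY$. Continuity extends this to all regular points of $Y$. ∎

The next estimate is linear in $K$. This is what makes averaging possible.

**Lemma 5.** *Suppose that on a ball $B(x_0,r)$ the field $w$ is bounded by $M$, is $M$-Lipschitz, and satisfies (8). Suppose that the roots $c_1,\dots,c_d$ over $x_0$ are distinct, and that for some $K\ge1$,*
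$$\min_j|\xi-c_j|\le K|x-x_0|\qquad\text{for all }(x,\xi)\in X\text{ with }|x-x_0|<r. \tag{9}$$
*Then*
$$|v(q)-v(p)|\le CK|q-p|$$
*for all $p,q\in X$ with $\pi(p)=x_0$ and $|\pi(q)-x_0|<r/2$. The constant $C$ depends only on $d$, $M$ and $r$.*

*Proof.* Translate so that $x_0=0$. For $0<s\le r$, consider the connected components of the union of the open discs $D(c_j,Ks)$. Call the set $I$ of indices belonging to one component an *$s$-cluster*. Denote that component by $U_{I,s}$. Its diameter is at most $2dKs$.

By (9) and continuity of roots, exactly $|I|$ roots, counted with multiplicity, lie in $U_{I,s}$ whenever $|x|<s$. Their mean $m_I(x)$ is holomorphic on $|x|<s$. Its germ at $0$ depends only on $I$, and not on $s$. Since $|m_I-m_I(0)|\le2dKs$, Cauchy's estimate gives $|dm_I|\le4dK$ on $|x|<s/2$.

Define the holomorphic function $a_I=dm_I(w(0))$. Let $|x|<s/2$, and let $\xi\in U_{I,s}$ be a root over $x$. By (8) and the Lipschitz bound on $w$,
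$$|\phi(x,\xi)-a_I(x)|\le|\phi(x,\xi)-(wm_I)(x)|+4dK\,|w(x)-w(0)|\le CKs. \tag{10}$$

Fix an index $j$. Put $s_\nu=2^{-\nu}r$, and let $I_\nu$ be the $s_\nu$-cluster containing $j$. The sets $I_\nu$ decrease. So at most $d-1$ of the functions $b_\nu=a_{I_{\nu+1}}-a_{I_\nu}$ are nonzero.

For $|x|<s_{\nu+1}/2$, apply (10) at both scales to a root in $U_{I_{\nu+1},s_{\nu+1}}\subset U_{I_\nu,s_\nu}$. This gives $|b_\nu(x)|\le CKs_\nu$. By Schwarz's lemma,
$$|b_\nu(x)-b_\nu(0)|\le CK|x|\qquad\text{for }|x|<s_{\nu+1}/2 .$$
Also $|a_{I_0}|\le4dKM$ on $|x|<r/2$, so $|a_{I_0}(x)-a_{I_0}(0)|\le CK|x|$ there. Adding at most $d$ nonzero terms, we get for every $\nu$
$$|a_{I_\nu}(x)-a_{I_\nu}(0)|\le CK|x|\qquad\text{for }|x|<s_\nu/2. \tag{11}$$

Now let $p=(0,c_i)$ and $q=(x,\xi)$. If $x=0$, the claim is (8). Otherwise choose $j$ with $|\xi-c_j|\le K|x|$, and choose $\nu$ with $s_\nu/4\le|x|<s_\nu/2$. Applying (10) at $q$ and at $(0,c_j)$, and then (11), gives
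$$|\phi(q)-\phi(0,c_j)|\le CK|x|.$$
By (8),
$$|\phi(0,c_j)-\phi(p)|\le M|c_j-c_i|\le M\big(K|x|+|\xi-c_i|\big).$$
Together with $|w(x)-w(0)|\le M|x|$, these inequalities prove the lemma. ∎

## 6. Averaging: proof of Theorem C

Some line in $V$ is not contained in $X$, so $F|_V\not\equiv0$. The zero set of its initial form has measure zero in $\mathbb P(V)$. Hence there is a point outside that zero set all of whose neighbourhoods meet $E$ in a non-null set.

Take this point as the $z$-axis, and use the coordinates and notation of Section 3. After shrinking $E$, we regard it as a non-null subset of $\{|u|\le\varepsilon\}$.

**Step 1. Inequality (1) holds for all $q\in X$ near $0$, without the condition $q\in p+V$.**

There is nothing to prove if $V=\mathbb C^n$. Otherwise fix one $u_0\in E$. Since $t|_S$ is a submersion, the hypothesis gives Lipschitz fields $w_1,\dots,w_e$ tangent to $\Delta_{u_0}$ such that the matrix $(w_it_j)$ is invertible at $0$. Multiplying by its inverse, which is Lipschitz near $0$, we arrange that $w_it_j=\delta_{ij}$. The lifts of these fields are bounded near $0$ by Lemma 4.

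Let $q\in X$ with $\pi_{u_0}(q)\notin\Delta_{u_0}$, and put $\tau=t(p)-t(q)$. Flow from $\pi_{u_0}(q)$ along $\sum\tau_iw_i$ for time one. By (7) the trajectory avoids $\Delta_{u_0}$. It therefore lifts to a path in $X$ starting at $q$, with speed at most $C|\tau|$. The endpoint $q'$ satisfies
$$q'\in X\cap(p+V),\qquad |q'-q|\le C|t(q)-t(p)|.$$
By density and compactness, such a point $q'$ exists for every $q\in X$ near $0$.

For every $u$ we have $|t(q)-t(p)|\le|\pi_u(q)-\pi_u(p)|$. So both $|q'-q|$ and $|\pi_u(q')-\pi_u(p)|$ are at most $C|\pi_u(q)-\pi_u(p)|$. Since $\rho_p\le1$, inequality (1) for $q'$ implies (1) for $q$, with a larger constant and a smaller $U$. Both remain independent of $p$ and $u$.

**Step 2. A family of lifts with uniform bounds.**

Fix a holomorphic tangent vector field $\theta$ on $S$. For each $u\in E$, choose a Lipschitz extension $w_u$ of $(\pi_u)_*\theta$ that is tangent to $\Delta_u$ and to all $\pi_u(Y_i)$. Let $v_u$ be its lift, formed in the coordinates $(\pi_u,z)$ and then expressed in the original coordinates. These changes of coordinates and their inverses are uniformly bounded.

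By Lemma 4, $v_u$ is tangent to $X$, to the $Y_i$ and to $S$. Since $\pi_u|_S$ is an embedding, $v_u|_S=\theta$.

For an integer $M$, let $E_M$ be the set of $u\in E$ such that, over the ball $|x|<1/M$:

* $w_u$ is defined, bounded by $M$ and $M$-Lipschitz, and satisfies (8) with constant $M$;
* $v_u$ is tangent to $X$ and to the $Y_i$, and equals $\theta$ on $S$.

The sets $E_M$ increase to $E$. Fix $M$ so large that $E_M$ is non-null and that, for all $|u|\le\varepsilon$, the part of $\{P_u=0\}$ over $|x|<1/M$ lies in $U$. Put $r=1/(2M)$. Let $X'$ be the intersection of $X$ with a small ball about $0$ on which $|\pi_u|<r/4$ for all $|u|\le\varepsilon$.

The fields $v_u$, for $u\in E_M$, are uniformly bounded on $X'$. Indeed, (8) bounds the difference between $w_u\xi_j$ and the derivative along $w_u$ of the mean of all the roots of $P_u$, and that mean is holomorphic in $(u,x)$.

Let $p\in X'\cap\Omega$. Then $c_0$ is one of the roots $c_1,\dots,c_d$. So if $\rho_p(u)>0$, Step 1 gives (9) with $K=C/\rho_p(u)$. Lemma 5 yields
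$$|v_u(q)-v_u(p)|\le C\,\frac{|q-p|}{\rho_p(u)}\qquad(u\in E_M,\ q\in X',\ q\neq p). \tag{12}$$
Here $C$ is independent of $u,p,q$, and the right side is $+\infty$ when $\rho_p(u)=0$.

**Step 3. The average.**

The map $u\mapsto v_u$ need not be measurable, so we average with a Hahn–Banach functional. The closure $T$ of $E_M$ is compact and has positive volume. For a bounded function $f:E_M\to\mathbb R$ and $u\in T$, put
$$f^*(u)=\lim_{s\to0}\ \sup\{f(u'):u'\in E_M,\ |u'-u|<s\},\qquad \mathcal N(f)=\frac1{\operatorname{vol}T}\int_Tf^*\,du.$$
The function $f^*$ is bounded and upper semicontinuous, and $\mathcal N$ is sublinear. Choose a linear functional $\Lambda\le\mathcal N$ on the space of bounded real functions on $E_M$. Testing on $\pm1$ shows that $\Lambda(1)=1$.

Apply $\Lambda$ to each real coordinate to define
$$v(q)=\Lambda\big(u\mapsto v_u(q)\big),\qquad q\in X'.$$
Any real affine equation satisfied by all the vectors $v_u(q)$ is satisfied by $v(q)$. So $v$ is tangent to $X$ and to the $Y_i$, and $v|_S=\theta$.

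The right side of (12) is a continuous function of $u\in T$ with values in $(0,+\infty]$. It therefore bounds $f^*$ when $f(u)=\alpha(v_u(q)-v_u(p))$ and $\alpha$ is a real linear form of norm one. By Lemma 2(a),
$$|v(q)-v(p)|\le\frac{C|q-p|}{\operatorname{vol}T}\int_T\frac{du}{\rho_p(u)}\le C'|q-p|$$
for all $p\in X'\cap\Omega$ and $q\in X'$.

Given arbitrary $q,q'\in X'$, let $p\in X'\cap\Omega$ tend to $q'$. The triangle inequality gives $|v(q)-v(q')|\le C'|q-q'|$. Thus $v$ is Lipschitz on $X'$. McShane's extension theorem, applied to each real coordinate, extends it to a Lipschitz vector field on $\mathbb C^n$. ∎

## 7. Proofs of Theorems A and B

**Lemma 6.** *If $X=\{F=0\}$ is L-trivial along $S=\{y=0\}\subset X$, then it has a bi-Lipschitz trivialization along $S$.*

*Proof.* Extend each $\partial/\partial t_i$ from $S$ to a Lipschitz field $v_i$ tangent to $X$. The matrix $(v_it_j)$ is the identity on $S$. Multiplying by its inverse, we may assume that $v_it_j=\delta_{ij}$ near $0$.

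Let $\Phi(y,t)$ be the image of $(y,0)$ under the time-one flow of $\sum t_iv_i$, where the coefficients $t_i$ are held constant. The inverse of $\Phi$ is obtained by flowing backwards. By Gronwall's inequality both maps are Lipschitz in $(y,t)$. The comparison of $|F(\Phi(y,t))|$ with $|F(y,0)|$ follows from (7), applied to $X$. The other conditions are immediate. ∎

### Proof of Theorem B

We show by induction on $m$ that $X$ is L-trivial along $S=\{y=0\}$. This is clear if $X$ is empty. If $m=1$ and $X$ is nonempty, the discriminant locus is empty, so $X=S$ and the claim is again clear.

Let $m\ge2$, and let $\mathcal G\subset GL_m(\mathbb C)$ be the given open set of coordinate systems. For $g\in\mathcal G$, let $\ell(g)$ be its last coordinate axis. These lines form a nonempty open subset of $\mathbb P^{m-1}$.

A small linear change of the first $m-1$ coordinates keeps $g$ in $\mathcal G$ and does not change $\ell(g)$. Hence $\Delta_{\ell(g)}$ is empty or satisfies the hypothesis of the theorem with $m-1$ in place of $m$. By induction it is L-trivial along $\pi_{\ell(g)}(S)$. Apply Theorem C with $V=\mathbb C^m\times\{0\}$, and then Lemma 6. ∎

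### Proof of Theorem A

We use two facts from Zariski's theory [Za, Theorem 5.1 and Proposition 5.3]. They are recalled, together with their complex analytic form, in [PP3, Section 2].

**(Z1)** The sets $\{\operatorname{dt}\ge\sigma\}$ are analytic. Each nonempty $X_\sigma$ is a manifold of pure codimension $\sigma$ in $X$, and $X_0$ is the regular part of $X$.

**(Z2)** For each singular point $q$ there is a nonzero polynomial $G_q$, in finitely many Taylor coefficients of positive order at $q$ of a holomorphic map $\pi$ to $\mathbb C^{n-1}$, with the following property. If $G_q(\pi)\ne0$, then $\pi$ is a submersion at $q$, it is finite on the germ $(X,q)$, and the discriminant locus of this germ has dimensionality type $\operatorname{dt}(X,q)-1$ at $\pi(q)$.

We prove the following statement by induction on $n$.

($*$) *Every holomorphic tangent vector field on the stratum $S$ through $0$ extends to a germ of Lipschitz vector field on $(\mathbb C^n,0)$ tangent to all strata of $X$.*

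This is clear when $X$ is smooth, and in particular when $n=1$. Suppose $X$ is singular at $0$. For $\sigma\ge1$ let $Y_\sigma=\overline{X_\sigma}$. By (Z1), it is empty or analytic of pure dimension $n-1-\sigma$. Choose a countable set $Q\subset\operatorname{Sing}X$ that contains $0$ and meets each $X_\sigma$, $\sigma\ge1$, in a dense subset.

Each $G_q$ is a nonzero continuous polynomial function on the Fréchet space of entire maps $\mathbb C^n\to\mathbb C^{n-1}$. By Baire's theorem there is such a map $\pi$ with $G_q(\pi)\ne0$ for all $q\in Q$. We may assume $\pi(0)=0$. Complete $x=\pi$ to local coordinates $(x,z)$, and restrict $X$ and $Q$ to this chart. In these coordinates the maps $\pi_u=x-zu$, for $u\in\mathbb C^{n-1}$, are linear.

Almost every $u$ has the following three properties.

1. $G_q(\pi_u)\ne0$ for every $q\in Q$. Indeed, each of these countably many polynomials in $u$ is nonzero at $u=0$.
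2. For every $q\in Q$, the line through $q$ with direction $(u,1)$ meets $X\setminus\{q\}$ only at regular points, and transversally. To see this, apply Sard's theorem to the map $(x-x(q))/(z-z(q))$ on the regular part of $X\setminus\{z=z(q)\}$. The image of $\operatorname{Sing}X$ under this map is null, since $\dim\operatorname{Sing}X\le n-2$.
3. $(u,1)\notin T_0S$.

Fix such a $u$, and let $\Delta_u$ be the discriminant locus of $\pi_u$ on $(X,0)$. For $q\in Q$ near $0$, property 2 shows that the germ of $\Delta_u$ at $\pi_u(q)$ is the discriminant locus of the single germ $(X,q)$. By property 1 and (Z2),
$$\operatorname{dt}(\Delta_u,\pi_u(q))=\operatorname{dt}(X,q)-1 .$$

By density, the germ $\pi_u(Y_\sigma)$ is contained in the closure of the stratum $(\Delta_u)_{\sigma-1}$. When nonempty, both germs have pure dimension $n-1-\sigma$. So $\pi_u(Y_\sigma)$ is a union of irreducible components of that closure. Since $0\in Q$, the same argument shows that $\pi_u(S)$ is the germ of the stratum of $\Delta_u$ through $0$.

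By induction, every holomorphic tangent field on $\pi_u(S)$ has a Lipschitz extension tangent to all strata of $\Delta_u$. This extension is tangent to $\Delta_u$ and, by continuity, to every $\pi_u(Y_\sigma)$. Theorem C, with $V=\mathbb C^n$, now gives Lipschitz extensions tangent to $X$ and to every $Y_\sigma$. As $X_\sigma$ is an open subset of the regular part of $Y_\sigma$, this proves ($*$).

Use the fields given by ($*$) in Lemma 6. The normalization made there preserves tangency to the strata. By uniqueness for Lipschitz differential equations, the set of times at which a trajectory lies in a given stratum is open. The same holds for the complement of $X$. Each trajectory in $X$ therefore stays in one stratum, and Theorem A follows. ∎
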